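\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\fg}{\f g}
\newcommand{\fa}{\f a}
\newcommand{\fs}{\f s}
\newcommand{\ev}{{\bar0}}
\newcommand{\od}{{\bar1}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\tb}{\widetilde{\f b}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Div}{div}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Lemma}[subsection]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The complete list of simple vectorial Lie superalgebras]{The complete list of simple linearly compact and of simple W-graded complex Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

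\begin{abstract}
We classify the simple infinite-dimensional linearly compact complex Lie superalgebras. We (1) prove that Kac's list becomes complete once exactly one series is added; (2) show that each algebra of this series has exactly one Weisfeiler grading, which corrects the Leites--Shchepochkina table of simple W-graded vectorial Lie superalgebras; (3) derive all this from Cartan's theorem applied to the even part, without using any earlier classification of Lie superalgebras.
\end{abstract}

\maketitle

\section{Setting of the problem. Steps of the proof. Results}

\textbf{The ground field is $\C$.} Throughout, $L$ is an infinite-dimensional linearly compact Lie superalgebra which is \emph{simple}: it has no closed ideals other than $0$ and $L$.

\subsection{Two problems}
Let $L_0\subset L$ be a maximal open subalgebra, and $L_{-1}$ a minimal $L_0$-submodule strictly containing it. For $i\ge1$, put
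\[
L_{-i-1}=[L_{-1},L_{-i}]+L_{-i},\qquad L_i=\{y\in L_{i-1}\mid [y,L_{-1}]\subset L_{i-1}\}.
\]
This is a \emph{Weisfeiler filtration}, or W-filtration \cite{W}. A grading $L=\prod_{i\ge-d}\fg_i$ that induces such a filtration is a \emph{W-grading}. The sums $\bigoplus\fg_i$ are the \emph{simple W-graded vectorial Lie superalgebras}. In the terminology of \cite{LSh}, Problem B is to list all $L$, and Problem A$'$ is to list all W-gradings.

The accepted answer to Problem B is Kac's list \cite{K,CK1,CK2}. The main theorem of \cite{LSh} answers Problem A$'$; see also \cite{CaKa}. Both answers have an omission. The purpose of this paper is to prove a list from which nothing is missing.

\subsection{The list}
The algebras in rows 6--10 are defined in Subsection~\ref{dens}, and $\Xi=\xi_1\cdots\xi_m$.
\begin{equation}\label{list}
\begin{array}{|r|l|l|}
\hline
1&\f{vect}(m|n)&m\ge1\\
2&\f{svect}'(m|n)&m\ge1,\ (m|n)\ne(1|0),(1|1)\\
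3&\f h(2k|n)&k\ge1\\
4&\f k(2k+1|n)&k\ge0\\
5&\f{le}(m)&m\ge3\\
6&\f{sle}(m;1),\quad \f{sle}(m;1+\Xi)&m\ge3;\ m\text{ even in the second case}\\
7&\f m(m)&m\ge2\\
8&\f b(m;c,1)&m\ge2,\ c\in\C\\
9&\f b(m;m+2,1+\tau\Xi)&m\ge3\text{ odd}\\
10&\tb(m):=\f b(m;m,1+\Xi)&m\ge2\text{ even}\\
11&\f{kas},\ \f{vle},\ \f{mb},\ \f{vas},\ \f{kle}&\\
\hline
\end{array}
\end{equation}
The rows other than 10 constitute Kac's list.

\subsection{The steps}
Step 1 shows that the even part of $L$ has a canonical quotient from Cartan's list. Step 2 treats gradings compatible with parity. Step 3 finds the non-positive part of $\gr L$ in the remaining cases. Steps 4 and 5 recover $L$ from this part. Step 6 studies row 10.

\begin{Theorem}[Solution to Problem B]\label{thB}
Every simple infinite-dimensional linearly compact Lie superalgebra is isomorphic to one in \eqref{list}. All these algebras are simple. The algebras $\tb(m)$ are pairwise non-isomorphic, and none is isomorphic to an algebra of another row.
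\end{Theorem}

\begin{Theorem}[Solution to Problem A$'$]\label{thA}
Up to automorphisms, $\tb(m)$ has exactly one W-grading. It has depth $1$, and
\[
\fg_{-1}=\Pi\Lambda(\xi),\qquad
\fg_0=\Big\{a\in\Lambda(\xi)\ \Big|\ \int a(1+\Xi)\,\mathrm{vol}_\xi=0\Big\}\ltimes\widetilde{\f{svect}}(0|m).
\]
Every other simple W-graded vectorial Lie superalgebra is a W-grading of an algebra in Kac's list.
\end{Theorem}

The W-gradings of the algebras in Kac's list are determined in \cite{CaKa}. We do not consider odd parameters, nor the non-graded maximal open subalgebras of $\tb(m)$.

\section{Background and examples}

We use the names of \cite{LSh}. The same name denotes an algebra with formal coefficients and its polynomial version. For graded or filtered algebras, ``transitive'' has its usual meaning.

\subsection{Known facts}\label{facts}\leavevmode

(F1) \emph{Cartan's theorem} \cite{GQS,Gu}. Suppose an infinite-dimensional linearly compact Lie algebra has a maximal open subalgebra containing no nonzero ideal. Then it is $\f{vect}(m)$, $\f{svect}(m)$, $\f h(2k)$ or $\f k(2k+1)$, or it is $\f{svect}(m)$ or $\f h(2k)$ extended by the Euler field. The four simple ones have a unique maximal open subalgebra. Also, the derived algebra of an irreducible linear Lie algebra containing a rank-one operator is $\f{sl}$ or $\f{sp}$.

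(F2) \emph{Realization} \cite{B}. A proper open subalgebra $L_0$ realizes $L$ by vector fields, transitively, on a formal supermanifold with tangent space $L/L_0$. Modules of tensor fields are coinduced from their fibers. Hence $L_0$-invariant vectors and subspaces of a fiber extend to invariant fields and subbundles. A field that $L$ preserves up to factors is zero if it vanishes at the origin. Symplectic, periplectic, contact and pericontact structures have Darboux coordinates \cite{Shan}. A volume form is standard in suitable coordinates if there is an even coordinate.

(F3) If $\fg=\gr L$ contains the grading operator, then $L$ is the completion of $\fg$ \cite[Cor.~2.2]{CK1}. In that case $\fg$ is simple, so $[\fg_1,\fg_{-1}]=\fg_0$.

(F4) The algebras in Kac's list are simple. The exceptional ones have the following properties \cite{Sh,CK2,LSh}.
\begin{itemize}
\item $\f{kas}$ is a proper graded subalgebra of $\f k(1|6)$ with the same non-positive part.
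\item $\f{vas}$ is the Cartan prolong of the spinor module over $\f{as}$. Its even part is $\f{vect}(4)$, and its odd part is $\Omega^1\otimes\mathrm{Vol}^{-1/2}$.
\item $\f{kle}$, in the compatible grading, is the prolong of its non-positive part. Its even part is $\f{svect}(5)$. Its odd part is $d\Omega^1$, with the wedge product as bracket.
\item $\f t=\f{vle}$ or $\f{mb}$, in the compatible grading, is the full prolong of its negative part, and $\f t_0=\f{sl}(3)\oplus\f{sl}(2)\oplus\C$. The nontrivial $\f{sl}(2)$-submodules of $\f t_\ev$ add up to $\C[x_1,x_2,x_3]\otimes\f{sl}(2)$, with the current bracket modulo $\f{sl}(2)$-invariants. Under this space, $\f t_{-1}\oplus\f t_{-3}$ generates $\f t_\od$.
\end{itemize}

(F5) The $\f{vect}(4)$-module $\Omega^1\otimes\mathrm{Vol}^{-1/2}$ is irreducible. The only proper nonzero closed $\f{svect}(5)$-submodule of $\Omega^2$ is $d\Omega^1$ \cite{R}.

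\subsection{Densities and their stabilizers}\label{dens}
Let $m\ge2$ and $\cO=\C[[q_1,\dots,q_m]][\xi_1,\dots,\xi_m,\tau]$. Here $\xi_i,\tau$ are odd, $\deg q_i=\deg\xi_i=1$ and $\deg\tau=2$. Put
\[
N=\sum(q_i\partial_{q_i}+\xi_i\partial_{\xi_i}),\qquad \Phi=\sum q_i\xi_i,\qquad \Delta=\sum\partial_{q_i}\partial_{\xi_i}.
\]
The pericontact algebra $\f m(m)$ consists of the fields
\[
M_f=(2-N)(f)\partial_\tau-\sum\big(f_{q_i}\partial_{\xi_i}+(-1)^{p(f)}f_{\xi_i}\partial_{q_i}\big)-(-1)^{p(f)}f_\tau N.
\]
We identify $M_f$ with $f\in\cO$. It has degree $\deg f-2$ and parity $p(f)+\od$. The bracket is $\{f,g\}=M_f(g)+2(-1)^{p(f)}f_\tau g$. The functions independent of $\tau$, modulo constants, form $\f{le}(m)$.

For $c\in\C$, put
\[
\Delta_c=\Delta+(N-c)\partial_\tau,\qquad \cL_f^c=M_f-(-1)^{p(f)}\Delta_c(f).
\]
Then $\cL^c$ is the action of $\f m(m)$ on the densities $\cO\cdot\mathrm{vol}^{1/2}\alpha^{(1-c)/2}$, where $\alpha$ is the pericontact form. The Leibniz rule gives
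\begin{equation}\label{cartan}
\Delta_{c-2}\Delta_c=0,\qquad
\cL^c_f(g)=f\Delta_{c-2}(g)-(-1)^{p(f)}\Delta_c(fg).
\end{equation}

\begin{Lemma}[Cohomology]\label{coh}
The space $\ker\Delta_{c-2}/\im\Delta_c$ is spanned by $\Xi$ if $c=m$, and by $\tau\Xi$ if $c=m+2$. In these two cases it is nonzero. Otherwise it is zero.
\end{Lemma}

\begin{proof}
On functions independent of $\tau$, the Poincar\'e lemma gives $\ker\Delta=\im\Delta\oplus\C\Xi$. We have
\[
\Delta_c(g_0+\tau g_1)=\Delta g_0+(N-c)g_1-\tau\Delta g_1.
\]
Thus, modulo $\im\Delta_c$, an element of $\ker\Delta_{c-2}$ has $g_1=\kappa\Xi$. Then $\Delta g_0=-\kappa(m-c+2)\Xi$, so both sides vanish, and $g_0\in\C\Xi$ modulo $\im\Delta$. The monomial $\tau\Xi$ never occurs in $\im\Delta_c$. The monomial $\Xi$ occurs only through $\Delta_c(\tau\Xi)=(m-c)\Xi$.
\end{proof}

\subsection{Rows 6, 8, 9 and 10}
Let $s$ be even, with $s(0)=1$ and $\Delta_{c-2}s=0$. By \eqref{cartan}, the stabilizer of the density $s$ is $s^{-1}\ker\Delta_c$. For $f,g$ in the stabilizer,
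\[
\{f,g\}s=\cL^{c+2}_f(gs)=-(-1)^{p(f)}\Delta_{c+2}(fgs).
\]
Therefore
\[
\f b(m;c,s):=s^{-1}\im\Delta_{c+2}
\]
is an ideal of the stabilizer and contains its derived algebra. Its associated graded algebra is $\f b(m;c,1)$, which is simple by (F4). \textbf{So $\f b(m;c,s)$ is simple.}

Doing the same without $\tau$, we let $\f{sle}(m;s)$ be the image of $s^{-1}\im\Delta$ in $\f{le}(m)$.

\section{Step 1. The even part}

Put $P=L_\ev$.

\begin{Lemma}[The Cartan quotient]\label{even}\leavevmode

\textup{(a)} No proper open subalgebra of $L$ contains $P$.

\textup{(b)} $P$ has no proper open ideals.

\textup{(c)} $P$ has a largest proper open subalgebra $P_0$. The quotient $\bar P$ of $P$ by the largest ideal contained in $P_0$ is $\f{vect}(m)$, $\f{svect}(m)$, $\f h(m)$ or $\f k(m)$.
\end{Lemma}

\begin{proof}
If $H\subset L$ is an open subspace, so is $\{y\mid[y,L]\subset H\}$. Hence every open subalgebra $P'\subset P$ is the even part of the open subalgebra
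\[
L(P')=P'\oplus\{y\in L_\od\mid [y,L_\od]\subset P'\}.
\]

(a) For such a subalgebra $L'$, the nontrivial module $U(L)/U(L)L'$ would be finite-dimensional. So would be $L$.

(b) Let $J$ be an open ideal of $P$. Then $P+L(J)$ is a subalgebra, so $[L_\od,L_\od]\subset J$ by (a). Thus $J\oplus L_\od$ is an open ideal of $L$, and $J=P$.

(c) By (b), the normalizer of a proper open subspace of $P$ is a proper open subalgebra. Let $P_0$ be a maximal one, and $J$ the largest ideal in it. By (b) and (F1), $P/J$ is one of the four simple algebras.

Let $P'$ be any proper open subalgebra. The filtration of $L$ defined by $L(P')$ gives a basis of $P'$-stable neighborhoods $H$ of zero in $P$. If $P'+J=P$, then each $H+J$ is an open ideal and equals $P$. Then the closed ideal $J$ is dense, which is absurd. So $(P'+J)/J$ is proper, and $P'\subset P_0$ by (F1).
\end{proof}

\begin{Lemma}[Open subalgebras]\label{open}
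If $L$ is an open subalgebra of a simple linearly compact $L'$, then $L=L'$.
\end{Lemma}

\begin{proof}
Otherwise the filtration of $L'$ defined by $L$ contains proper open ideals of $L$.
\end{proof}

\subsection{The choice of filtration}
Put $T=P/P_0$, so $m=\dim T$. The algebra $P_0$ acts on $T$ as $\f{gl}(m)$, $\f{sl}(m)$ or $\f{sp}(m)$, except in the \emph{contact case} $\bar P=\f k(m)$, $m\ge3$. There $T$ has exactly one proper nonzero submodule, a hyperplane, on which $P_0$ acts as $\f{csp}$.

For $m\ge2$, let $\fs\subset P_0$ be the simple ideal of a Levi subalgebra that maps onto this $\f{sl}$ or $\f{sp}$. The $\fs$-module $L$ is a product of finite-dimensional modules.

\textbf{Let $L_0$ have the least codimension among the proper open subalgebras containing $P_0$.} It is maximal, and its even part is $P_0$. Fix a W-filtration, and put
\[
\fg=\gr L,\qquad \fa=\fg_0,\qquad V=\fg_{-1}=E\oplus F,
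\]
with $E$ even and $F$ odd. The $\fa$-module $V$ is faithful and irreducible. If $F=0$, then $L=P$ is in Cartan's list. So we assume $F\ne0$.

\begin{Lemma}[Consequences of growth]\label{growth}\leavevmode

\textup{(a)} If $a\in\fg_{-i}$ is even and nonzero, $i>0$, then $[a,\fg]\supset\fg_-$.

\textup{(b)} For each nonzero $\alpha\in E^*$, there is a nonzero homogeneous $w\in V$ such that $w\otimes\alpha$ belongs to $\fa$ and annihilates $\fg_{-2}$.
\end{Lemma}

\begin{proof}
Since $\bar P$ has growth $m$, we have $\dim L/L_j\ge Cj^m$ for some $C>0$. The same holds for the depth-one filtration defined by $L_0$.

(a) The operator $\ad a$ is locally nilpotent on $\fg$. So the functionals killed by a power of $a$ form a submodule of the graded dual $\fg^*$. Let $I$ be its annihilator, a graded ideal.

Suppose $I\subset\fg_{\le-2}$. Then a power of $a$ kills $V^*$. By transitivity, $V^*$ generates $\fg^*_{\ge-1}$ over $U(\fg_-)$. Since $\dim(\fg_-)_\ev=m$, the PBW theorem bounds the growth by $m-1$, a contradiction.

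So $I\supset V$, by transitivity and irreducibility, and $I\supset\fg_-$. Hence every functional vanishing on $[a,\fg]$ vanishes on $\fg_-$.

(b) Put $\mathcal V=L/L_0$. Let $\f c\subset S(\mathcal V^*)\otimes\mathcal V$ be the graded algebra of the depth-one filtration. The $S(T)$-module $\f c^*$ is finitely generated and has growth $m$, so its support is all of $T^*$. The same is true of $\f c^*/\mathcal V_\od\f c^*$, because $\mathcal V_\od$ acts nilpotently.

Extend $\alpha$ to $T$. A nonzero functional on the fiber of this module at $\alpha$ is an element $e^\alpha w$ of the completion of $\f c$, with $w\in\mathcal V$. So some element of $L_0$ acts on $\mathcal V$ as $w\otimes\alpha$. It preserves $V$, so $w\in V$. It therefore acts by zero on $\mathcal V/V$.
\end{proof}

\section{Step 2. Compatible gradings}

Let $E=0$. Then $\fg_i$ has the parity of $i$, and $\fa$ is a reductive Lie algebra whose center acts on $V$ by scalars. The space $\fg_{-2}\ne0$ is a semisimple submodule of $T$, hence irreducible.

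If $\dim\fg_{-2}$ is even, the central element $-1$ of the group of $\fs$ acts on $V$ by $\pm1$. It then acts trivially on $[V,V]=\fg_{-2}$, which is absurd. So $\fg_{-2}=T$, the depth is at most $3$, and $m$ is odd. If $m\ge3$, then $\fs=\f{sl}(m)$.

\subsection{The case $m=1$}
The identity $[u,[u,u]]=0$ gives $\fg_{-3}=0$. So $\fg\subset\f k(1|n)=\C[t]\otimes\Lambda(V)$, where $n=\dim V$. Since $P_0$ acts nontrivially on $T$, we have $\fa=\C t\oplus\f r$, with $\f r\subset\f o(n)=\Lambda^2V$ irreducible. In particular $n\ne2$, and (F3) applies.

As $\fg$ is simple, the ideal $I$ in the proof of Lemma~\ref{growth}(a) is $\fg$. So $\fg^*$ is a free graded $\C[\partial_t]$-module. Hence $\fg$ is spanned by the homogeneous components of $e^tS$, where
\[
S=\{a\in\Lambda(V)\mid e^ta\in L\}.
\]
Indeed, a homogeneous functional killing $e^tS$ is divisible by $\partial_t-1$, and so is zero. In particular, $\f r$ is the projection of $S$ to $\Lambda^2V$.

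The generating function $\theta_i$ acts on $S$ as $\theta_i-\partial_{\theta_i}$. Identify $\Lambda(V)$ with the Clifford algebra $\mathrm{Cl}$. Then $S$ is a nonzero $\mathbb Z/2$-graded left ideal, stable under commutators with $\f r$.

Put $\f n=\{b\in\Lambda^2V\mid Sb=0\}$. This is a subalgebra normalized by $\f r$. It is the orthogonal complement of $\f r$ for the trace form of $\mathrm{Cl}$, so $\f o(n)=\f r\oplus\f n$. Thus both summands are ideals, and irreducibility gives $\f r=\f o(n)$, $\f n=0$.

Now $S$ is stable under right multiplication by $\mathrm{Cl}_\ev$. If $S=\mathrm{Cl}$, then $L=\f k(1|n)$. Otherwise $n=2k$ and $S=\mathrm{Cl}\cdot(1+\kappa\Theta)$, where $\Theta=\theta_1\cdots\theta_n$ and $\kappa$ takes one of two opposite nonzero values. The condition $\f n=0$ gives $k\ge3$.

By homogeneity, $L$ contains $f_\lambda=e^{\lambda t}(1+\kappa\lambda^k\Theta)$ for all $\lambda$. Their contact bracket is
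\[
2e^{(\lambda+\mu)t}\Big(\mu-\lambda+\kappa\Theta\big(\mu^{k+1}+(k-1)(\lambda\mu^k-\mu\lambda^k)-\lambda^{k+1}\big)\Big).
\]
It must equal $2(\mu-\lambda)f_{\lambda+\mu}$. The coefficient of $\lambda^2\mu^{k-1}$ gives $\binom k2=k$, so $k=3$. A reflection exchanges the two values of $\kappa$. This argument also applies to $\f{kas}$, by (F4). Hence $L\simeq\f{kas}$.

\subsection{The case $m=2k+1\ge3$: the negative part}
Write $V=V_1\otimes V_2$, where $V_1$ is the irreducible $\fs$-module of highest weight $\lambda$. Let $e_i\in T$ have weight $\varepsilon_i$, and let $x_i$ be the dual basis. Let $w\in V_1\otimes u$ and $f\in V_1\otimes u'$ be the highest and lowest vectors of $V$.

The vector $w\otimes f$ generates $V\otimes V$, so $[w,f]\ne0$. Its weight is fixed by the longest Weyl element $w_0$, whence
\begin{equation}\label{mid}
\lambda+w_0\lambda=\varepsilon_{k+1}.
\end{equation}
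Also $[f,f]=0$, since no $\varepsilon_i$ is twice a weight.

Each $\fs$-constituent of $\fg_{-3}$ has a highest weight $\lambda+\varepsilon_i$. Since $\fg_{-3}=[e_m,V]$ by Lemma~\ref{growth}(a), we have $i=m$. The lowest weight is then $w_0\lambda+\varepsilon_1$, so $[e_m,f]=0$.

By the same lemma, there is $y\in\fg_1$ of weight $\lambda-\varepsilon_m$ with $[e_m,y]=w$. Then $[e_m,[y,f]]=[w,f]\ne0$. So $[y,f]$ is a nonzero root vector for $\varepsilon_{k+1}-\varepsilon_m$. It kills $f$, because $[f,f]=0$. This means $\lambda_1=\lambda_{k+1}$, and \eqref{mid} gives $V_1=\Lambda^kT^*$. If $\fg_{-3}\ne0$, then $\lambda+\varepsilon_m$ is dominant. In that case $k=1$, and $\fg_{-3}$ is a quotient of $V_2$.

The bracket on $V$ is the wedge product times a nondegenerate form on $V_2$, skew for odd $k$. We have $f=x_1\wedge\dots\wedge x_k\otimes u'$. Take $g=x_J\otimes u''$, where $|J|=k$, $k+1\in J$, $m\notin J$ and $u''\ne0$. In the Jacobi identity
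\[
[[y,f],g]+[[y,g],f]=\pm[y,[f,g]],
\]
the first term is a nonzero element of $V_1\otimes u''$. By weights, $[y,g]$ lies in $\fs$, and it vanishes if $J$ meets $\{k+2,\dots,m\}$. The bracket $[f,g]$ vanishes if $J$ meets $\{1,\dots,k\}$.
\begin{itemize}
\item If $k\ge3$, the choice $J\supset\{1,k+1,k+2\}$ gives a contradiction.
\item If $k=2$, the choice $J=\{1,3\}$ gives $u''\in\C u'$. So $\dim V_2=1$.
\item If $k=1$, then $[f,g]\in\C e_3$, and $u''\in\C u+\C u'$. So $\dim V_2=2$ and $\fa\supset\f{sl}(V_2)$.
\end{itemize}

\subsection{The case $m=3$}
Now $\fg_-$ is the negative part of $\f t=\f{vle}$ or $\f{mb}$, so $\fg\subset\f t$. Lift $\f{sl}(2)=\f{sl}(V_2)$ to $P_0$.

Suppose $\fg\cap(\C[x]\otimes\f{sl}(2))=\f{sl}(2)$. Then $P$ is the direct sum of $\f{sl}(2)$ and its centralizer, contrary to Lemma~\ref{even}(b). So the intersection contains a nonconstant element. By differentiation it contains all $x_i\otimes\f{sl}(2)$, and hence all of $\C[x]\otimes\f{sl}(2)$.

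By (F4), $\fg\supset\f t_\od$. Simplicity of $\f t$ gives $\fg=\f t$, and (F3) identifies $L$.

\subsection{The case $m=5$}
An element $y\in\fg_1$ defines the linear $2$-form $\eta\colon v\mapsto[v,y]$. For $u\in V$, the element $[y,u]$ acts on $T$ as the linear vector field $X=\pm\eta\wedge u$.

Take $u=dx_1\wedge dx_2$. Then $X$ kills $x_1$ and $x_2$. The algebra $\f{gl}(5)$ acts on $V$ as on $2$-forms twisted by $\mathrm{Vol}^{-1/2}$. So $[[y,u],u]=0$ gives $\Div X=0$. Decomposable forms span $V$, so $[\fg_1,V]\subset\fs$. By (F3), $\fa\ne\f{gl}(5)$. Hence $\fa=\f{sl}(5)$ and $\fg\subset\f{kle}$.

It follows that $P\to\bar P=\f{svect}(5)$ is bijective. The quotient map $L_\od\to V$ induces a $P$-map $L_\od\to\Omega^2$, which on leading terms is the inclusion $\fg_\od\subset d\Omega^1$. By (F5), it identifies $L_\od$ with $d\Omega^1$. The bracket $L_\od\times L_\od\to P$ is determined by its value at the origin, so it is the wedge product. Thus $L=\f{kle}$.

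\section{Step 3. Incompatible gradings: the non-positive part}

Let $e=\dim E>0$ and $n=\dim F>0$. By Lemma~\ref{growth}(a), $E$ is an irreducible submodule of $T$. So $E=T$, or $E$ is the contact hyperplane.

\begin{Proposition}[The five cases]\label{five}
One of the following holds.

\textup{(1)} The depth is $1$ and $\fa\supset\f{sl}(V)$.

\textup{(2)} $\f{osp}(n|e)\subset\fa\subset\f{cosp}(n|e)$, and $\fg_-$ is $V$ or the Heisenberg superalgebra.

\textup{(3)} $m\ge3$, $F=E^*$, $\f{spe}(m)\subset\fa\subset\f{cpe}(m)$, and $\fg_-$ is $V$ or $\f m(m)_-$.

\textup{(4)} The depth is $1$, and $V$ is the spinor module over $\fa=\f{as}$.

\textup{(5)} The depth is $1$, the superdimension of $V$ is $2|2$ or $3|4$, and $F$ has a $P_0$-stable hyperplane.

Moreover, for $e\ge2$, the $\fs$-module $F$ has no constituent isomorphic to $E$.
\end{Proposition}

The proof occupies this section. By irreducibility, $\fa_\od E=F$, and no nonzero vector of $F$ is killed by $\fa_\od$.

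Take $w\otimes\alpha$ as in Lemma~\ref{growth}(b). Put $x=w\otimes\alpha$ if $w$ is even. If $w$ is odd, put $x=[y,w\otimes\alpha]$, where $y\in\fa_\od$ and $yw\ne0$. Then
\begin{equation}\label{x}
x\in\fa_\ev\text{ kills }\fg_{-2},\text{ and has rank $1$ on $E$ and rank $\le1$ on $F$.}
\end{equation}

\subsection{The case $e=1$}
Here $\fa_\od\subset F\oplus F^*$ projects onto both summands. If $w$ is even, $\ad x$ separates them.

If $w$ is odd, choose $(f,\varphi)\in\fa_\od$ with $\varphi(w)=1$. Its bracket with $(w,0)$ acts semisimply on $F\oplus F^*$, and its $(-1)$-eigenspace is $\ker\varphi\subset F$. So $\fa_\od$ contains $\ker\varphi$ and $w$, hence $F$, hence $F^*$.

In both cases $\fa\supset\f{sl}(V)$. Since $T=E$, the space $\fg_{-2}$ is odd, and is a quotient of $E\otimes F$. On $E$, the operator $x$ is a scalar $\kappa\ne0$. On $F$, its eigenvalues lie in $\{0,\kappa\}$. So $x$ is invertible on $E\otimes F$, and $\fg_{-2}=0$. This is case (1).

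\subsection{The $\fs$-module $F$ for $e\ge2$}
Consider a composition factor $U\otimes U'$ of the $\fa_\ev$-module $F$, where $U$ is a nontrivial irreducible $\fs$-module. The element $x$ acts on it as $x_\fs\otimes1+1\otimes x'$ with $x_\fs\ne0$. This operator has rank at least $\dim U'$.

By \eqref{x} and (F1), there is at most one such factor, and it is $E$ or $E^*$. Thus $F=F_1\oplus F_0$, where $F_0$ is trivial under $\fs$, and $F_1$ is $0$, $E$ or $E^*$. If $F_1\ne0$, the action on that factor shows:
\begin{equation}\label{tie}
\begin{minipage}{.82\textwidth}
for $y\in\fa_\ev$, the block $F_1\to F_1$ of $y$ differs by a scalar from the operator that $y|_E$ induces on $F_1$.
\end{minipage}
\end{equation}

\subsection{The case $F_1=0$}
If $\fs=\f{sl}(e)$ with $e\ge3$, then $E\not\simeq E^*$. So $\fa_\od=(E^*\otimes F)\oplus(E\otimes F^*)$, and $\fa\supset\f{sl}(V)$.

Let $\fs=\f{sp}(E,\omega)$. Then $\fa_\od=E\otimes M$, where $M\subset F\oplus F^*$ projects onto both summands. The element $v\otimes(f,\varphi)$ acts by $u\mapsto\omega(v,u)f$ on $E$, and by $g\mapsto\varphi(g)v$ on $F$.

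Put $\gamma=\varphi'(f)-\varphi(f')$. Modulo $\fs$, the bracket of $v\otimes(f,\varphi)$ and $v'\otimes(f',\varphi')$ acts as
\begin{equation}\label{br}
\begin{aligned}
&u\mapsto\tfrac\gamma2\big(\omega(v,u)v'-\omega(v',u)v\big)&&\text{on }E,\\
&\omega(v,v')(f\otimes\varphi'-f'\otimes\varphi)&&\text{on }F.
\end{aligned}
\end{equation}
If $\gamma$ vanishes on $M$, then $M$ is the graph of a nondegenerate symmetric form, and $\f{osp}\subset\fa\subset\f{cosp}$. For $e\ge4$ this is forced, since $\f{csp}(E)$ contains \eqref{br} for all $v,v'$ only if $\gamma=0$.

Let $e=2$. Then \eqref{br} shows that $M$ is stable under $B\oplus(-B^*)$, where
\[
B=f\otimes\varphi'-f'\otimes\varphi-\gamma/2 .
\]
For $n=1$, either $M=F\oplus F^*$ or $\gamma=0$. Let $n\ge3$.

Suppose $(f,0)\in M$ with $f\ne0$. Take $(f',\varphi')\in M$ with $\varphi'(f)=2$. The $1$-eigenspace of $B\oplus(-B^*)$ is $\C f\oplus f^\perp$, so $f^\perp\subset M$. Symmetrically, $(0,\psi)\in M$ with $\psi\ne0$ implies $\psi^\perp\subset M$. Since $n\ge3$, either of these situations gives $M=F\oplus F^*$.

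Otherwise $M$ is the graph of a nondegenerate form $\beta$. Put $\Gamma=\beta-\beta^t$. Stability of $M$ reads
\[
\Gamma(f',g)f+\Gamma(g,f)f'+\Gamma(f,f')g=0\qquad\text{for all }f,f',g\in F.
\]
So $\Gamma=0$. Thus the only case other than $\f{sl}$, $\f{gl}$, $\f{osp}$ and $\f{cosp}$ is $e=n=2$.

\subsection{The case $F_1\ne0$}
By \eqref{tie}, every $w\ne0$ with $w\otimes\alpha\in\fa$ is odd and has a nonzero $F_1$-component. These operators, with zero, form a closed invariant cone, which contains a highest weight vector. So $\fa$ contains the Cartan component $\fa^+$ of $E^*\otimes F_1$.

For $y\in\fa_\od$, let $y_i\colon F_i\to E$ be its blocks. For $b\in\fa^+$, the bracket $[y,b]$ has the blocks $y_1b$ on $E$ and $by_1$ on $F_1$. We apply \eqref{tie}.
\begin{itemize}
\item If $F_1\simeq E$, then $\fa^+=\fs$ and $y_1$ commutes with $\fs$. So $y_1$ is a scalar.
\item If $F_1=E^*\not\simeq E$, then $\fa^+=S^2E^*$, and $b(y_1+y_1^t)$ is a scalar for all $b$. So $y_1\in\Lambda^2E$.
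\end{itemize}
In both cases, the blocks $y_1$ fill the indicated irreducible module.

\emph{The subspace $F_1$ is $\fa_\ev$-stable.} Given $0\ne g\in F_0$, take $y$ in the $E$-isotypic component of $\fa_\od$ with $yg\ne0$. Then $y_1=0$. So $[y,b]=by_0$ maps $g$ to a nonzero vector of $F_1$ for some $b$. Hence $F_0$ contains no nonzero submodule, and the nontrivial composition factor is a submodule.

\emph{The case $F_1\simeq E$ is impossible.} Put $I=(L_0)_\od$. Let $\widetilde F\supset I$ be the preimage of $F_1$, and put
\[
I'=\{y\in I\mid[y,\widetilde F]\subset P_0\}.
\]
Then $\widetilde F/I'=F_1\oplus\C z$ as an $\fs$-module. It carries a $P_0$-equivariant symmetric bracket with values in $T$, and $[z,f]=f$ for $f\in F_1=E$. This bracket vanishes on $F_1$, because $\Hom_\fs(S^2E,T)=0$.

If $y\in P_0$ and $yf=f'+\kappa z$, then $0=[yf,f]=\kappa f$. So $F_1\subset\widetilde F/I'$ is $P_0$-stable. Its preimage, together with $P_0$, is an open subalgebra. Its codimension is less than that of $L_0$ by $e-1$, contrary to the choice of $L_0$.

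So $F_1=E^*$, $\fs=\f{sl}(m)$ and $e=m\ge3$.

\emph{Suppose $F_0\ne0$.} If $m\ge4$, isotypic projection puts $E^*\otimes F_0$ and $E\otimes F_0^*$ in $\fa$. Their brackets violate \eqref{tie}.

If $m=3$, the $E^*$-isotypic component of $\fa_\od$ is $E^*\otimes M$, where $M\subset F_0\oplus\C$ projects onto both summands. The element $\alpha\otimes(f,\kappa)$ acts by $u\mapsto\alpha(u)f$ on $E$, and by $\beta\mapsto\kappa\,\alpha\wedge\beta$ on $F_1$. The bracket of two such elements sends $\beta\in F_1$ to
\[
(\alpha\wedge\alpha'\wedge\beta)(\kappa'f-\kappa f')\in F_0.
\]
This must vanish, so $\dim F_0=1$. We get the superdimension $3|4$, with the stable hyperplane $F_1$.

\emph{Suppose $F_0=0$.} Then $\fa_\od=S^2E^*\oplus M$, where $M\subset\Lambda^2E^*\oplus\Lambda^2E$ projects onto $\Lambda^2E$. If $M$ contained $\Lambda^2E^*$, the brackets $[\Lambda^2E^*,\Lambda^2E]$ would violate \eqref{tie}. So $M$ is the graph of an $\fs$-map $\Lambda^2E\to\Lambda^2E^*$.

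If this map is zero, then $\f{spe}(m)\subset\fa\subset\f{cpe}(m)$. Otherwise $m=4$, and $V$ is the spinor module over $\f{as}$. In that case $[M,M]$ contains the identity, and $\fa=\f{as}$, since $\fa_\ev$ preserves $M$.

\subsection{The depth for $e\ge2$}
By \eqref{x}, the ideal of $\fa$ annihilating $\fg_{-2}$ contains $\fs$. In all the cases found, it then contains $[\fs,\fa_\od]=\fa_\od$. So functionals on $\fg_{-2}$ give anti-symmetric forms on $V$ that are invariant under $\fs$ and $\fa_\od$. These operators act irreducibly, so a nonzero form of this kind is nondegenerate.

If $F_1=0$, such a form is even, and its invariance says that $M$ is the graph of a symmetric form. If $F_1=E^*$, it is odd, and $F_0=0$. For $\f{as}$ there is none, as $\fa_\od$ generates the identity. So $\fg_{-2}=0$, except that it may be one-dimensional in cases (2) and (3).

Then $\fg_{-3}$ is a quotient of the irreducible module $V\otimes\fg_{-2}$. The even part of this module has dimension $e$, and there is no room for it in $T$. So $\fg_{-3}=0$.

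\subsection{The remaining case $e=n=2$}
The depth is $1$ and $M\ne F\oplus F^*$. Suppose that $F$ has no stable line. Then $\fa\supset\f{sl}(F)$, and $M$ is the graph of a skew form $\beta$. By \eqref{br}, $\fa_\ev=\fs\oplus\f{sl}(F)\oplus\C\,\mathrm{id}$. So $[\fg_1,V]=\fa$ by (F3).

View $y\in\fg_1$ as a supersymmetric map $V\times V\to V$.

If $y$ is even, then $y(f)=\sum v_i\otimes B_if\in E\otimes F$, with the $v_i$ a basis. Antisymmetry of $y(f)f'$ makes each $B_i$ a scalar. So $y(u)$ is a scalar on $F$ for $u\in E$.

If $y$ is odd, then $y(u)=\sum A_iu\otimes f_i$, with the $f_i$ a basis. Symmetry of $y(u)u'$ gives $A_i\in\fs$. So $y(f)$ is traceless on $E$, and hence on $F$. But antisymmetry gives $y(f)f'=\varphi(f)f'-\varphi(f')f$ for some $\varphi\in F^*$, and this operator has trace $\varphi(f)$. So $\varphi=0$.

Thus $[\fg_1,V]$ has no $\f{sl}(F)$-component, a contradiction. Proposition~\ref{five} is proved. \qed

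\section{Step 4. Cases (1), (2) and (4)}

\subsection{Case (1)}
We have $L\subset\f{vect}(m|n)$, with coordinates $x_a,\xi_b$. The algebra $\f{svect}'(m|n)$ is the derived algebra of $\f{svect}(m|n)$. It is spanned by the divergence-free fields $D_{ij}(g)=\partial_jg\,\partial_i\pm\partial_ig\,\partial_j$, where $i,j$ run over the coordinates. We show that $\fg$ contains them all.

Differentiating in the $\xi_b$, we find in $\fg$ fields of arbitrarily high degree with coefficients in $\C[x]$. After bracketing with $x_a\partial_{\xi_1}$ if necessary, these fields are odd. Applying $\f{sl}(m)\oplus\f{sl}(n)$ and the $\partial_{x_a}$, we get $\C[x]\partial_{\xi_b}\subset\fg$.

Brackets with $\xi_{b'}\partial_{x_1}$, $b'\ne b$, then give $f\partial_{\xi_b}\in\fg$ for all $f$ independent of $\xi_b$. These fields and their brackets with the $\xi_b\partial_j$, $j\ne\xi_b$, span all $D_{\xi_bj}(g)$.

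Let $i,j$ be even and $g$ independent of $\xi_1$. Then
\[
D_{ij}(g)=\pm D_{i\xi_1}(\xi_1\partial_jg)\pm D_{j\xi_1}(\xi_1\partial_ig),\qquad
[\xi_1\partial_i,D_{ij}(g)]=D_{ij}(\xi_1\partial_ig).
\]
So $\fg\supset\f{svect}'(m|n)$.

If $\fa=\f{sl}(V)$, then $L$ preserves a volume form by (F2). Being simple, it lies in $\f{svect}'(m|n)$, and so equals it. The superdimension $1|1$ does not occur, because $\xi\partial_x\notin\f{svect}'(1|1)$.

If $\fa=\f{gl}(V)$, then $\Div\fg_1\ne0$ by (F3). So the $\f{svect}'$-module $\Div\fg$ contains $\xi_1$, and hence all $D_{\xi_1x_1}(g)(\xi_1)=\pm\partial_{x_1}g$. Thus $L$ is open in $\f{vect}(m|n)$, and equals it by Lemma~\ref{open}.

\begin{Lemma}[Closed $2$-forms]\label{closed}
In depth $1$, the algebra $L$ preserves a symplectic form in case \textup{(2)}, and a periplectic form in case \textup{(3)}.
\end{Lemma}

\begin{proof}
By (F2), $L$ preserves a nondegenerate $2$-form $\omega$ up to factors. The value at the origin of $d\omega$ modulo $\Omega^1\wedge\omega$ is $\fs$-invariant.

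In case (2), this value comes from $\Lambda^3E^*\oplus(E^*\otimes S^2F^*)$. In case (3), it comes from $(\Lambda^2E^*\otimes E)\oplus S^3E$. Neither module has invariants. So $d\omega=\theta\wedge\omega$, and $d\theta\wedge\omega=0$.

In case (2), multiplication by $\omega$ is injective because $n>0$. So $d\theta=0$.

In case (3), multiplication by $\omega$ is a Koszul differential, exact in degrees below $m$. So $d\theta=f\omega$ with $f$ odd. Differentiating gives $df=\pm f\theta$. Since $f(0)=0$, we get $f=0$.

Thus we can rescale $\omega$ to be closed. The factors by which $L$ multiplies it are then constants. They define a character of $L$, which must be zero.
\end{proof}

\subsection{Case (2)}
In depth $1$, we have $L\subset\f h(2k|n)$. Write generating functions in $p,q,\theta$. Differentiation in $\theta$, irreducibility of the $S^jE^*$ under $\fs$, and differentiation in $p,q$ give $\C[p,q]\subset\fg$. For $f$ independent of $\theta_b$, we have $\{p_1\theta_b,f\}=\pm\theta_b\partial_{q_1}f$. By induction $\fg$ contains all functions, and $L=\f h(2k|n)$.

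In depth $2$, we are in the contact case. So $\fa=\f{cosp}$, (F3) applies, and $\fg\subset\f k(2k+1|n)$ with $k\ge1$. Let $\fg^{(j)}$ be the space of coefficients of $t^j$ in the elements of $\fg$ of degree at most $j$ in $t$. These spaces decrease with $j$.

The growth of $\fg$ is $2k+1$, so $\fg^{(0)}$ is infinite-dimensional. By the preceding argument it is the whole Poisson superalgebra. Each $\fg^{(j)}$ is an ideal in it, so is $0$, $\C$ or everything. The growth excludes the first two possibilities. Hence $L=\f k(2k+1|n)$.

\subsection{Case (4)}
By (F3) and (F4), $L\subset\f{vas}$. Since $P_0$ acts on $T$ as $\f{gl}(4)$, we have $\bar P=\f{vect}(4)$. So $P=\f{vas}_\ev$. By (F5), $L=\f{vas}$.

\section{Step 5. Cases (3) and (5)}

Put $\cB=\Delta\C[q,\xi]$. Note that $\cB$ and the $\xi_i\xi_j$ span a space containing $\f{spe}(m)$.

\begin{Lemma}[Generation]\label{gen}\leavevmode

\textup{(a)} An infinite-dimensional graded subalgebra of $\f m(m)$ that contains $\f m(m)_-$, $\f{sl}(m)$ and the $\xi_i\xi_j$ contains $\cB$.

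\textup{(b)} Let $S\subset\C[q,\xi]$ be stable under brackets with $\cB$ and the $\xi_i\xi_j$. If $S$ contains a nonzero linear form, then $S\supset\cB$.
\end{Lemma}

\begin{proof}
We first get $\C[q]$. In (a), brackets with $1$ and then with the $q_i$ produce polynomials in $q$ of arbitrarily high degree. Apply $\f{sl}(m)$ and the $\xi_i$. In (b), $S$ contains $q_1$ by irreducibility under $\f{spe}(m)$, and $\{\Delta(g\xi_1\xi_2),q_1\}=\pm\partial_{q_2}g$ for $g\in\C[q]$.

So we have all $\Delta(g\xi_J)$ with $g\in\C[q]$ and $|J|\le1$. For $j\in J$ and $i\notin J$,
\[
\{\xi_i\xi_j,\Delta(g\xi_J)\}=\pm\Delta(\partial_{q_j}g\,\xi_i\xi_J).
\]
Induction on $|J|$ finishes the proof.
\end{proof}

\begin{Lemma}[Normal form of an invariant density]\label{normal}
Let a transitive subalgebra of $\f m(m)$ annihilate an even $s$, $s(0)=1$, under $\cL^c$. After a change of coordinates, one of the following holds:
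\[
s=1;\qquad s=1+\Xi,\ c=m\text{ even};\qquad s=1+\tau\Xi,\ c=m+2\text{ odd}.
\]
For a transitive subalgebra of $\f{le}(m)$, we can achieve $s=1$, or $s=1+\Xi$ with $m$ even.
\end{Lemma}

\begin{proof}
Put $\sigma=\Delta_{c-2}s$. For $f$ in the subalgebra, \eqref{cartan} gives $f\sigma=\pm\Delta_c(fs)$. Hence $\Delta_{c-2}(f\sigma)=0$. Also $\Delta_{c-4}\sigma=0$. By \eqref{cartan} again, $\cL^{c-2}_f\sigma=0$. So $\sigma$ is invariant. Being odd, it vanishes at the origin, and therefore $\sigma=0$.

By Lemma~\ref{coh}, the component of $s$ of degree $j\ge1$ is $\Delta_ch$, with $h$ odd of degree $j+2$, plus possibly a multiple of $\Xi$ or $\tau\Xi$. The automorphism $\exp(-M_h)$ removes $\Delta_ch$ and does not change lower terms. The new $s$ is invariant under the conjugate subalgebra, so we can continue with $j+1$. The product of these automorphisms converges.

The remaining monomial must be even, and a dilation makes its coefficient $0$ or $1$. The same proof works without $\tau$.
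\end{proof}

\subsection{Case (3) of depth 1}
By Lemma~\ref{closed}, $L\subset\f{le}(m)$. We pass to generating functions, adjoining the constants. By Lemma~\ref{gen}(a), $\fg\supset\cB$.

If $\fa=\f{spe}(m)$, there is an invariant $s$ by (F2). Normalize it by Lemma~\ref{normal}. Then the simple algebra $L$ lies in $\f{sle}(m;s)$. It is open there, because $\ker\Delta=\cB\oplus\C\Xi$. By Lemma~\ref{open}, $L=\f{sle}(m;s)$.

If $\fa=\f{pe}(m)$, then $\bar P=\f{vect}(m)$, and $\fa_\ev$ acts faithfully on $T$. So a lift of $q_1^2\partial_{q_1}\in\bar P$ lies in $L_1$. Its leading term is $\pm q_1^2\xi_1$ plus terms cubic in $\xi$. Hence $\Delta\fg$ contains a nonzero linear form, and $\Delta\fg=\cB$ by Lemma~\ref{gen}(b). So $L$ is open in $\f{le}(m)$, and equals it.

\subsection{Case (5): passage to a pericontact structure}\label{pass}
Here $m=2$ or $3$, and $\fs=\f{sl}(m)$. Put $I=(L_0)_\od$, and let $\cH\subset L_\od$ be the preimage of the stable hyperplane. Put
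\[
D=P\oplus\cH,\qquad L_0'=\{y\in D\mid[y,D]\subset D\}.
\]
The even part of the subalgebra $L_0'$ contains $P_0$. It is not $P$, since otherwise $D$ would be a subalgebra, contrary to Lemma~\ref{even}(a). So it is $P_0$.

The bracket induces a nondegenerate odd form on $D/L_0'$. Thus $D/L_0'=E\oplus E^*$. By (F2), $L$ is a transitive subalgebra of $\f m(m)$ with isotropy subalgebra $L'_0$.

Consider the bracket $\cH\times\cH\to T$. Its radical lies in $I$, because $\fa_\od$ kills no vector of $F$. The image of $I$ in $\Hom(\cH/I,E)$ has dimension $m$. So the radical has codimension greater than $m$ in $\cH$, and cannot contain $(L_0')_\od$. This says that the new degree-zero component contains the $\xi_i\xi_j$.

\subsection{Subalgebras of $\f m(m)$}
Cases (3) of depth 2 and (5) are now in the same situation. The algebra $L\subset\f m(m)$ is transitive, and $\gr L$ contains $\f{sl}(m)$ and the $\xi_i\xi_j$. In this subsection, $L_i$, $\fg$, $\fa$ and $V$ refer to the filtration induced from $\f m(m)$. By Lemma~\ref{gen}(a), $\fg\supset\cB$, and so $\fa\supset\f{spe}(m)$.

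\emph{We claim that $\partial_\tau\fg_1\ne0$.} Suppose not, and let $z\in L_\od$ be an $\fs$-invariant lift of $1\in\fg_{-2}$. Then $[L_1,z]\subset L_0$. So $y\mapsto[y,z]$ induces an odd $\fs$-map
\[
\fa\longrightarrow L/(L_0+\C z)\simeq E\oplus E^*.
\]
This map is zero, since $\fa_\ev$ does not contain $E^*$ and $\fa_\od=S^2E^*\oplus\Lambda^2E$ does not contain $E$. Also, $[z,z]$ is $\fs$-invariant and hence lies in $P_0$.

So $L_0+\C z$ is a subalgebra of codimension $m|m$, with irreducible quotient $E\oplus E^*$. If the subalgebra chosen in Step 1 had codimension $m|m+1$, this contradicts its minimality. If it had codimension $2|2$, the new one is minimal too. Since $E^*\simeq E$ for $m=2$, this contradicts the last assertion of Proposition~\ref{five}. The claim is proved.

By Lemma~\ref{gen}(b), $\partial_\tau\fg\supset\cB$. In particular, $1\in\partial_\tau\fa$. Two possibilities remain.

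(i) $\fa=\f{spe}(m)\oplus\C(\tau+\beta\Phi)$. Put $c=m\beta$. Then $\Delta_c\fa=0$, so by (F2) there is an invariant density $s$. Normalize it by Lemma~\ref{normal}. Then $L\subset\f b(m;c,s)$.

In $\ker\Delta_c$, both the elements independent of $\tau$ and the coefficients of $\tau$ lie in $\cB\oplus\C\Xi$. So $\fg$ has finite codimension in $\ker\Delta_c$. By Lemma~\ref{open}, $L=\f b(m;c,s)$. These are rows 8--10.

(ii) $\fa=\f{cpe}(m)$. By (F3), $[\fg_1,V]=\fa$. Put $\fg^\circ=\fg\cap\C[q,\xi]$.

Suppose $\Delta\fg_1^\circ=0$. Then on $\fg_1$ we have $\Delta_0y=\theta(y_\tau)$, where $\theta$ is an even $\f{spe}(m)$-endomorphism of the space of linear forms. By Schur's lemma, $\theta$ is a scalar $c$. So the subalgebra $\ker\Delta_c$ contains $\fg_1$ and $V$, and hence $\f{cpe}(m)$. This is false.

Therefore $\Delta\fg^\circ=\cB$ by Lemma~\ref{gen}(b), and $\fg^\circ$ has finite codimension in $\C[q,\xi]$. The space $\partial_\tau\fg$ contains $\{\fg^\circ,\xi_1\}=\partial_{q_1}\fg^\circ$, so it also has finite codimension. Thus $L$ is open in $\f m(m)$, and equals it.

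\textbf{This proves that the list \eqref{list} is complete.}

\section{Step 6. The algebras $\tb(m)$}

Let $m$ be even, $s=1+\Xi$, and $L=\tb(m)$. By Lemma~\ref{coh}, $L$ consists of those $f$ in the stabilizer of $s$ for which $fs$ does not involve the monomial $\tau\Xi$. The function $\tau+\Phi$ lies in the stabilizer, but not in $L$. The function
\[
h=s^{-1}(\tau+\Phi)=\tau+\Phi-\tau\Xi
\]
lies in $L$. Note that $M_{\tau+\Phi}=2(\tau\partial_\tau+\sum q_i\partial_{q_i})$.

\subsection{End of the proof of Theorem \ref{thB}}
The number $m=\dim P/P_0$ is an invariant by Lemma~\ref{even}. So is the property
\begin{equation}\label{split}
\text{for every $y\in P_0$, the semisimple part of $\ad y$ is inner.}
\end{equation}

Take an algebra outside row 10, with its standard filtration (the compatible one for $\f{vle}$, $\f{mb}$, $\f{kle}$). Then $P_0=\f l\oplus(P\cap L_1)$, where $\f l$ is a reductive subalgebra acting semisimply on $L$. In rows 6 and 9, it is the subalgebra of even linear fields, and it preserves $s$.

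Let $y\in P_0$, and let $y_s\in\f l$ be the semisimple part of its $\f l$-component. After conjugation by $\exp(P\cap L_1)$, the element $y-y_s$ commutes with $y_s$ and is pronilpotent. So \eqref{split} holds.

In $\tb(m)$, the functions $\tau+\Phi$ and $\tau\Xi$ commute, and the second has positive degree. So the semisimple part of $\ad h$ is $\ad(\tau+\Phi)$. It is not inner, since $\tau+\Phi\notin L$ and the centralizer of $L$ in $\f m(m)$ is zero. So \eqref{split} fails. \qed

\subsection{Proof of Theorem \ref{thA}}
The completion of a simple W-graded algebra is simple. So the last assertion follows from Theorem~\ref{thB}.

\emph{Existence.} Put $\deg q_i=\deg\tau=1$ and $\deg\xi_i=0$. This grades $L$, with $\fg_{-1}=\Pi\Lambda(\xi)$. The component $\fg_0$ is spanned by two kinds of functions:
\begin{itemize}
\item $\sum q_iv_i(\xi)$, where $\sum v_i\partial_{\xi_i}$ preserves $s\,\mathrm{vol}_\xi$; these act on $\fg_{-1}$ as vector fields;
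\item $(\tau+\Phi)a(\xi)$, where $\int as\,\mathrm{vol}_\xi=0$; these act as multiplication by $\pm2a$.
\end{itemize}
The admissible $a$ generate the algebra $\Lambda(\xi)$, and the vector fields are transitive. So $\fg_{-1}$ is irreducible, and the grading is a W-grading.

\emph{Uniqueness.} The $\f{sl}(m)$-invariant functions are spanned by $1,\Phi,\Xi$ and their products with $\tau$. Since $\Delta_m(\tau\Phi)\ne0$, the invariants in $L_\od$ are spanned by $1$ and $\Xi$. On this plane, $\ad h$ is a Jordan block. Hence $L_\od$ has only one closed $P_0$-stable hyperplane.

So every automorphism of $L$ preserves the pericontact structure and the origin, which are recovered from this hyperplane as in Subsection~\ref{pass}. In particular, a grading is given by a semisimple field $M_f$ that vanishes at the origin and normalizes $L$.

Then $\cL^m_fs$ is $L$-invariant, so it is a multiple of $s$. By \eqref{cartan} it lies in $\im\Delta_m$, so it is zero by Lemma~\ref{coh}. Thus $f\in L\oplus\C(\tau+\Phi)$.

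The even fields of this algebra that vanish at the origin form the semidirect sum of $\f{sl}(m)\oplus\C(\tau+\Phi)$ and a pronilpotent ideal. So after conjugation $M_f$ is diagonal:
\[
\deg\xi_i=b_i,\qquad \deg q_i=d-b_i,\qquad \deg\tau=d,\qquad \sum b_i=0.
\]
The elements $s^{-1}q_i^j\in L$ show that $\deg q_i>0$, since the grading has finite depth and finite-dimensional components. Hence $d>0$.

Suppose some $b_l<0$. The subalgebra $\prod_{i\ge0}\fg_i$ preserves the ideal of $\cO$ generated by the coordinates of positive degree. By transitivity, the stabilizer of this ideal in $L$ is proper. It contains $(\tau+\Phi)\xi_l\in L$, because the corresponding field maps $\cO$ into the ideal $(q,\tau)$. This element has degree $b_l<0$. So $\prod_{i\ge0}\fg_i$ is not maximal.

Hence in a W-grading all $b_i=0$. Then $d=1$, since $\fg_{-1}\ne0$. \qed

\section{On history}

The serial examples, and then the five exceptional ones, are due to Leites, Alekseevsky and Shchepochkina; see \cite{Sh} and the account in \cite{LSh}. The classification was published by Kac \cite{K}, with parts supplied by Cheng and Kac \cite{CK1,CK2}. Cantarini and Kac \cite{CaKa} found the maximal open subalgebras of the algebras in that list.

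Row 10 is a filtered deformation of $\f b'_\infty(m)$, and it is absent from the lists in these papers. In \cite{LSh} it is lost in Step~4, in the case $\fg_{-1}=\Pi\Lambda(\xi)$. There $\fg_0$ is taken to be graded by the powers of $\xi$, which excludes $\widetilde{\f{svect}}(0|m)$.

Several ideas used above come from earlier work.
\begin{itemize}
\item Rank-one operators go back to \cite{GQS}, and are the main tool of \cite{LSh}.
\item The choice of a maximal subalgebra adapted to the even part, the strong transitivity of Lemma~\ref{growth}(a), and the use of extreme vectors in compatible gradings are from Kac \cite{K}, who builds on Guillemin \cite{Gu}.
\item Stabilizers of deformed densities occur in \cite{CK1}, which credits one of them to Kochetkov.
\item Formula \eqref{cartan} is a pericontact version of Khudaverdian's formula for semidensities \cite{Kh}. The proof of Lemma~\ref{normal} is a formal version of Moser's argument.
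\end{itemize}
What shortens the present proof is the systematic use of Lemma~\ref{even}, together with the passage from one open subalgebra to another.

\subsection{Comparison of notation}
Rows 1--5 and 7 are Kac's $W$, $S$, $H$, $K$, $HO$ and $KO$. Row 6 consists of $SHO$ and $SHO^\sim$. Row 8 is $SKO(m,m+1;c/m)$; in \cite{LSh} it is $\f b_\lambda(m)$ or its derived algebra, with $\lambda=2/(m-c)$. Row 9 is $SKO^\sim$. Row 11 consists of $E(1,6)$, $E(3,6)$, $E(3,8)$, $E(4,4)$ and $E(5,10)$.

\begin{thebibliography}{CaKa}

\bibitem[B]{B} Blattner R., Induced and produced representations of Lie algebras. Trans. Amer. Math. Soc. 144 (1969), 457--474.

\bibitem[CaKa]{CaKa} Cantarini N., Kac V., Infinite-dimensional primitive linearly compact Lie superalgebras. Adv. Math. 207 (2006), 328--419.

\bibitem[CK1]{CK1} Cheng S.-J., Kac V., Generalized Spencer cohomology and filtered deformations of $\mathbb Z$-graded Lie superalgebras. Adv. Theor. Math. Phys. 2 (1998), 1141--1182; Addendum, ibid. 8 (2004), 697--709.

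\bibitem[CK2]{CK2} Cheng S.-J., Kac V., Structure of some $\mathbb Z$-graded Lie superalgebras of vector fields. Transform. Groups 4 (1999), 219--272; Errata (with N.~Cantarini), ibid. 9 (2004), 399--400.

\bibitem[Gu]{Gu} Guillemin V., Infinite-dimensional primitive Lie algebras. J. Differential Geom. 4 (1970), 257--282.

\bibitem[GQS]{GQS} Guillemin V., Quillen D., Sternberg S., The classification of the irreducible complex algebras of infinite type. J. Analyse Math. 18 (1967), 107--112.

\bibitem[K]{K} Kac V., Classification of infinite-dimensional simple linearly compact Lie superalgebras. Adv. Math. 139 (1998), 1--55.

\bibitem[Kh]{Kh} Khudaverdian H., Semidensities on odd symplectic supermanifolds. Comm. Math. Phys. 247 (2004), 353--390.

\bibitem[LSh]{LSh} Leites D., Shchepochkina I., The classification of simple complex Lie superalgebras of polynomial vector fields and their deformations. arXiv:2406.16760.

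\bibitem[R]{R} Rudakov A., Irreducible representations of infinite-dimensional Lie algebras of Cartan type. Math. USSR-Izv. 8 (1974), 835--866; Irreducible representations of infinite-dimensional Lie algebras of types $S$ and $H$. Ibid. 9 (1975), 465--480.

\bibitem[Shan]{Shan} Shander V., Analogues of the Frobenius and Darboux theorems for supermanifolds. C. R. Acad. Bulg. Sci. 36 (1983), 309--311.

\bibitem[Sh]{Sh} Shchepochkina I., Five exceptional simple Lie superalgebras of vector fields and their fourteen regradings. Represent. Theory 3 (1999), 373--415.

\bibitem[W]{W} Weisfeiler B., Infinite-dimensional filtered Lie algebras and their connection with graded Lie algebras. Funct. Anal. Appl. 2 (1968), 88--89.

\end{thebibliography}
\end{document}
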